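# W*-superrigidity of double boundary inclusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice in a semisimple group $G$ over local fields, taken modulo the center, and let $H$ be the centralizer of a maximal split torus. Houdayer and Ioana proved that the inclusion $L\Gamma\subset L^\infty(G/H)\rtimes\Gamma$ remembers the Weyl group of $G$. We prove that it remembers $\Gamma$ and its action, among all nonsingular actions of all countable groups. There is no assumption of higher rank, arithmeticity or property (T). We also describe all isomorphisms between these inclusions. For irreducible lattices in real Lie groups, Fuchsian groups included, the inclusion is a complete invariant of the pair $\Gamma<G$.

## 1. Introduction

Let $G=\prod_{i=1}^d\mathbf G_i(k_i)$, where each $k_i$ is a local field and $\mathbf G_i$ is a connected, simply connected, $k_i$-isotropic, almost $k_i$-simple group. Let $S<H<P$ be the products of the groups of rational points of maximal split tori, of their centralizers, and of minimal parabolic subgroups. Let $\mathscr W$ be the Weyl group and put $\bar G=G/Z(G)$. For a lattice $\Gamma<\bar G$, set
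$$M=L\Gamma\ \subset\ \mathscr M=L^\infty(G/H)\rtimes\Gamma .$$
As a measured $G$-space, $G/H$ is $X\times X$, where $X=G/P$. Each $w\in\mathscr W$ defines an automorphism $\Theta_w$ of $\mathscr M$ which fixes $M$ pointwise and satisfies $\Theta_w(F)(gH)=F(gwH)$.

### Previous results

Houdayer and Ioana [HI], building on [BFGW], proved for irreducible lattices in characteristic zero that the $\Theta_w$ are the only automorphisms of $\mathscr M$ fixing $M$ pointwise. Hence $M\subset\mathscr M$ remembers the finite group $\mathscr W$. This invariant does not separate lattices in the same group, and it is always $\mathbb Z/2$ in rank one.

In higher rank, Boutonnet and Houdayer [BH] showed that $M\subset L^\infty(X)\rtimes\Gamma$ remembers the rank. A C*-version for products of rank one groups is in [HL]. More recently, a solution of Connes' rigidity problem for the factors $L\Gamma$ of higher rank arithmetic lattices was announced in [O2], as reported in [SF]. For the lattices covered there, the recovery of the group below overlaps with that announcement. We do not use it.

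In rank one, $L\Gamma$ need not remember $\Gamma$. Surface group factors are free group factors [FG], and the isomorphism of all free group factors was announced in [O1]. So no theorem about $L\Gamma$ alone can give the following result.

### New results

**Theorem A.** *Let $\Gamma<\bar G$ be any lattice. Let $\Lambda\curvearrowright Z$ be any nonsingular action of a countable group on a standard probability space. Let $\Psi:\mathscr M\to L^\infty(Z)\rtimes\Lambda$ be a $\ast$-isomorphism with $\Psi(M)=L\Lambda$.*

*Then there are a group isomorphism $\delta:\Gamma\to\Lambda$, a $\delta$-equivariant nonsingular isomorphism $\Delta:G/H\to Z$, a character $\chi:\Gamma\to\mathbb T$ and a unitary $u\in L\Lambda$ such that*
$$\Psi(Fu_g)=\chi(g)\,u\,(F\circ\Delta^{-1})\,v_{\delta(g)}\,u^*\qquad(F\in L^\infty(G/H),\ g\in\Gamma).$$

*The same holds with $G/H$ replaced by $(\partial\Gamma\times\partial\Gamma,\nu\otimes\nu)$, where $\Gamma$ is a torsion-free non-elementary hyperbolic group and $\nu$ is the harmonic measure of a finitely supported, symmetric, generating random walk.*

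Here $u_g$ and $v_s$ denote the canonical unitaries.

Given two lattices $\Gamma_j<\bar G_j$, a *boundary conjugacy* is a pair $(\delta,\psi)$ consisting of an isomorphism $\delta:\Gamma_1\to\Gamma_2$ and a $\delta$-equivariant nonsingular isomorphism $\psi:X_1\to X_2$. Together with a character $\chi$ of $\Gamma_1$, it defines an isomorphism of inclusions
$$\Psi_{\chi,\delta,\psi}(Fu_g)=\chi(g)\,\big(F\circ(\psi\times\psi)^{-1}\big)\,u_{\delta(g)}.$$

**Theorem B.** *Every isomorphism $\mathscr M_1\to\mathscr M_2$ carrying $M_1$ onto $M_2$ has the form $\operatorname{Ad}(u)\circ\Theta_w\circ\Psi_{\chi,\delta,\psi}$, with $u\in\mathcal U(M_2)$ and $w\in\mathscr W_2$. If $\mathcal N$ denotes the normalizer of $\Gamma$ in the group of nonsingular automorphisms of $X$, then*
$$\{\Psi\in\operatorname{Aut}\mathscr M:\Psi(M)=M\}\big/\operatorname{Ad}\mathcal U(M)\ \cong\ \big(\operatorname{Hom}(\Gamma,\mathbb T)\times\mathscr W\big)\rtimes(\mathcal N/\Gamma).$$
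*The automorphisms fixing $M$ pointwise are the $\Theta_w$.*

The last sentence recovers the main theorem of [HI].

**Corollary C.** *Let $\Gamma_j<\bar G_j$ be irreducible lattices in connected semisimple real Lie groups with trivial center and no compact factors. The inclusions $M_j\subset\mathscr M_j$ are isomorphic if and only if some Lie group isomorphism $\bar G_1\to\bar G_2$ carries $\Gamma_1$ onto $\Gamma_2$. In this setting $\mathcal N=\{\rho\in\operatorname{Aut}\bar G:\rho(\Gamma)=\Gamma\}$.*

For example, each finite-area hyperbolic once-punctured torus gives an irreducible inclusion of $L\mathbb F_2$ in the hyperfinite $\mathrm{II}_\infty$ factor. Two of these inclusions are isomorphic exactly when the surfaces are isometric.

Theorem A becomes false if $G/H$ is replaced by $G/P$.

**Proposition D.** *There is a lattice $\Gamma<\mathrm{PSL}_2(\mathbb Q_3)$ such that $L\Gamma\subset L^\infty(G/P)\rtimes\Gamma$ is isomorphic to an inclusion $L\Lambda\subset L^\infty(Y)\rtimes\Lambda$ with $\Lambda\not\cong\Gamma$.*

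### Method

The argument of [HI] uses that an automorphism fixing $M$ pointwise is $\Gamma$-equivariant. In Theorem A there is no equivariance to start from.

In Section 4 we show that $L^\infty(X)\rtimes\Gamma$ is automatically of the form $L^\infty(Y)\rtimes\Lambda$. In Section 5 we use the flip of $X\times X$ to identify $L^\infty(X^n)\rtimes\Gamma$ with $L^\infty(Y^n)\rtimes\Lambda$ for every $n$. In Section 6, a fundamental domain in $X^3$ produces the unitary $u$.

The view of $X\times X$ and its Weyl group follows Bader and Furman [BF]. Lemma 5.1 is a form of the double ergodicity theorem of Das and Peterson [DP]. Fundamental domains in $\mathbb B(L^2M)$ appear in [IPR].

## 2. Three lemmas on crossed products

Let $\Lambda\curvearrowright Z$ be a nonsingular action. Put $B=L^\infty(Z)$, $\mathscr N=B\rtimes\Lambda$ and $N=L\Lambda$. Write $\sigma_s=\operatorname{Ad}v_s$, let $E:\mathscr N\to B$ be the canonical expectation, and let $\tau=E|_N$ be the trace. For $a\in N$, let $\hat a$ be the corresponding vector of $L^2N=\ell^2\Lambda$. We use two standard descriptions [Ta, §X.1].

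*The standard form.* We have $L^2\mathscr N=\bigoplus_s v_sL^2(Z)$. For $\xi\in L^2(Z)$ and $b\in B$ we have $b\xi=\xi b$, and $\xi\mapsto v_s\xi v_s^*$ is the Koopman representation. The projection $e_B$ onto $L^2(Z)$ satisfies $e_Bx\xi=E(x)\xi$ for $x\in\mathscr N$ and $\xi\in L^2(Z)$.

*The regular representation.* There is a normal embedding $\mathscr N\to B\,\bar\otimes\,\mathbb B(L^2N)$, written $x\mapsto(\pi_z(x))_{z\in Z}$, with
$$\langle\pi_z(x)\hat a,\hat b\rangle=E(b^*xa)(z),\qquad \pi_z(a)=a\qquad(a,b\in N).\tag{2.1}$$
The matrix of $x$ is $x_{s,t}=E(v_s^*xv_t)$. The image consists of all bounded matrices over $B$ satisfying $x_{sk,tk}=\sigma_k^{-1}(x_{s,t})$. In particular, if all Fourier coefficients of $x$ lie in an invariant von Neumann subalgebra $B_0\subset B$, then $x\in B_0\rtimes\Lambda$.

Let $\mathrm d:\mathbb B(L^2N)\to\ell^\infty\Lambda$ be the expectation onto the diagonal in the basis $(\hat v_s)$. Unital completely positive (ucp) maps are not assumed normal.

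**Lemma 2.1.** *Every equivariant ucp map $m:\ell^\infty\Lambda\to B$ extends to an $N$-bimodular ucp map $\tilde m:\mathbb B(L^2N)\to\mathscr N$ with $E\circ\tilde m=m\circ\mathrm d$.*

*Proof.* Let $\tilde m(Q)$ have matrix entries $m(\mathrm d(v_s^*Qv_t))$. Each finite corner depends on $Q$ through a ucp map. So the matrix is bounded and $\tilde m$ is ucp. Equivariance of $m\circ\mathrm d$ shows that $\tilde m(Q)\in\mathscr N$. Comparing entries shows that $\tilde m$ extends $m$ and is the identity on $N$. Thus $N$ lies in its multiplicative domain. ∎

In the next two lemmas, **assume that $N'\cap\mathscr N=\mathbb C$.**

**Lemma 2.2.** *Let $(c_s)_{s\in\Lambda}$ be positive elements of $B$ such that $\sum_sc_s$ is bounded and $\sigma_t(c_s)=c_{tst^{-1}}$ for all $s,t$. Then $c_s=0$ for $s\ne e$.*

*Proof.* Since $\sigma_s(c_s)=c_s$, we have $c_sv_s=c_s^{1/2}v_sc_s^{1/2}$. By the Cauchy–Schwarz inequality, $\sum_sc_sv_s$ converges weakly to an element of $\mathscr N$. This element commutes with every $v_t$, so it is a scalar. ∎

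**Lemma 2.3.** *Let $D$ be a unital $\Lambda$-C\*-algebra, $\Phi:D\to\mathscr N$ an equivariant ucp map, and $m=E\circ\Phi$. Let $\mathcal V\subset D$ be an invariant subset. Suppose there is $r<\infty$ such that, for every finite family $(F_k)$ in $\mathcal V$, the matrix $[m(F_k^*F_l)(z)]_{k,l}$ has rank at most $r$ for almost every $z$. Then $\Phi=m$ on $\mathcal V$.*

*Proof.* We may assume that $\mathcal V$ is a single orbit, hence countable. Let $q_z$ be the projection of $\ell^2\Lambda$ onto the closed span of the vectors $\pi_z(\Phi(F))\hat1$, $F\in\mathcal V$. It depends measurably on $z$.

The Gram matrices of these vectors satisfy
$$[E(\Phi(F_k)^*\Phi(F_l))]\le[m(F_k^*F_l)]$$
by the Schwarz inequality. So $q_z$ has rank at most $r$ almost everywhere.

Put $c_s(z)=\langle q_z\hat v_s,\hat v_s\rangle$. Then $\sum_sc_s\le r$. The unitary $\hat v_s\mapsto\hat v_{tst^{-1}}$ sends $\pi_z(x)\hat1$ to $\pi_{tz}(\sigma_t(x))\hat1$, so it conjugates $q_z$ to $q_{tz}$. Thus $\sigma_t(c_s)=c_{tst^{-1}}$. By Lemma 2.2, the range of $q_z$ lies in $\mathbb C\hat1$. This means that $\Phi(F)\in B$ for all $F\in\mathcal V$. ∎

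## 3. The dynamical hypotheses

Let a countably infinite group $\Gamma$ act by homeomorphisms on a compact metrizable space $X$, with a quasi-invariant probability measure $\nu$ of full support. Put $A=L^\infty(X^2,\nu^{\otimes2})$. Let $\theta_\pm:L^\infty(X)\to A$ be the first and second coordinate embeddings, with images $A_\pm$. Set
$$M=L\Gamma\ \subset\ \mathscr B_\pm=A_\pm\rtimes\Gamma\ \subset\ \mathscr M=A\rtimes\Gamma .$$
Let $\Theta$ be the automorphism of $\mathscr M$ that fixes $M$ pointwise and exchanges the two coordinates. We consider four hypotheses.

* **(H1)** The action $\Gamma\curvearrowright(X,\nu)$ is essentially free and amenable. In particular there is an equivariant ucp map $\ell^\infty\Gamma\to L^\infty(X)$ [Zi].
* **(H2)** $M'\cap\mathscr M=\mathbb C$.
* **(H3)** There are equivariant normal unital $\ast$-homomorphisms $\theta_1,\dots,\theta_r:L^\infty(X)\to A$ such that every equivariant ucp map $C(X)\to A$ is a convex combination of their restrictions. The only equivariant ucp map $C(X)\to A_+$ is $\theta_+$.
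* **(H4)** The action $\Gamma\curvearrowright(X^3,\nu^{\otimes3})$ has a measurable fundamental domain.

**Proposition 3.1.** *These hypotheses hold in both settings of Theorem A. For lattices, the maps in (H3) are $\Theta_w\circ\theta_+$, $w\in\mathscr W$.*

This is essentially known; compare [BFGW, BF, HI]. We include a proof.

*Proof for lattices.* Let $U$ be the unipotent radical of $P$ and $w_0$ the longest element of $\mathscr W$. Let $\nu$ be invariant under a good maximal compact subgroup $K$, so that $G=KP$. We use the following standard facts. See [Bo, §21] and [Ma, Chapters I–II] for (a)–(d), and [CHH] for (e).

(a) $X$ is the disjoint union of the orbits $UwP$, and only the orbit with $w=e$ is a single point. Some $a\in S$ satisfies $a^kna^{-k}\to e$ for all $n\in U$.

(b) The map $gH\mapsto(gP,gw_0P)$ identifies $G/H$ with a conull open subset of $X^2$. We have $P\cap wPw^{-1}=H$ only for $w=w_0$.

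(c) In a unitary representation of $G$, every $S$-fixed vector is $G$-fixed.

(d) A noncentral element of $G$ fixes only a null subset of $X$.

(e) The function $\Xi(g)=\int(dg\nu/d\nu)^{1/2}d\nu$ lies in $L^p(G)$ for every $p>2$.

Hypothesis (H1) follows from (d) and the amenability of $P$.

For (H3), let $\tilde\Gamma<G$ be the preimage of $\Gamma$. An equivariant ucp map $C(X)\to A$ is given by an equivariant Borel map $\beta:G/H\to\operatorname{Prob}(X)$. Put $\gamma(\tilde\Gamma g)=g^{-1}\beta(gH)$. Then $\gamma(\omega h)=h^{-1}\gamma(\omega)$ for $h\in H$. So the average of $\gamma$ over the probability space $\tilde\Gamma\backslash G$ is an $a$-invariant measure on $X$.

By (a), each sequence $a^kx$ converges to one of the points $wP$. Hence this average, and therefore almost every $\gamma(\omega)$, is carried by these points. The weights $\gamma(\omega)(\{wP\})$ are $H$-invariant functions of $\omega$, so they are constant by (c). Thus
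$$\beta(gH)=g\lambda\quad\text{a.e.},\qquad\lambda=\sum_w\alpha_w\delta_{wP}.$$
If the ucp map takes values in $A_+$, then $\lambda$ is $P$-invariant, and (a) forces $\lambda=\delta_P$. This proves (H3).

Suppose $g\in\Gamma$ has a finite conjugacy class. Its centralizer is a lattice, and the uniqueness statement in (H3) for that lattice shows that $g$ acts trivially on $X$. So $g=e$, and $\Gamma$ is ICC.

The Fourier coefficients of an element of $M'\cap\mathscr M$ form a bounded map $G/H\to\ell^2\Gamma$ that is equivariant for the conjugation representation. This is an $H$-fixed vector of the representation induced to $G$. By (c) the map is constant, and by the ICC property its value is a multiple of $\delta_e$. This proves (H2).

For $k$ in a fixed compact set, $\Xi(gk)/\Xi(g)$ is bounded above and below. So (e) and discreteness give $\sum_{g\in\Gamma}\Xi(g)^3<\infty$. Hence $\sum_g(dg\nu^{\otimes3}/d\nu^{\otimes3})^{1/2}<\infty$ almost everywhere. On almost every orbit in $X^3$, the Radon–Nikodym weights therefore attain their maximum on a finite nonempty set. Choosing the least point of this set for a Borel linear order gives a transversal. By freeness it is a fundamental domain.

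*Proof for hyperbolic groups.* The measure $\nu$ is nonatomic, and $(\partial\Gamma,\nu)$ is the Poisson boundary [K1]. Nontrivial elements have exactly two fixed points. This gives (H1). Every bounded equivariant measurable map from $X^2$ to a separable unitary $\Gamma$-module is essentially constant [K2]. Since $\Gamma$ is ICC, (H2) follows as above.

The action on distinct triples is free and proper. So there is an equivariant Borel map $c$ from distinct triples to $\Gamma$, which gives (H4).

If $\beta:X^2\to\operatorname{Prob}(X)$ is equivariant, then
$$(x,y)\mapsto\int_{X\setminus\{x,y\}}\delta_{c(x,y,z)}\,d\beta_{x,y}(z)\in\ell^2\Gamma$$
is equivariant for the regular representation, so it vanishes. Hence $\beta_{x,y}=\alpha\delta_x+(1-\alpha)\delta_y$, where $\alpha$ is constant by ergodicity. This gives (H3). ∎

**In Sections 4–6 we assume only (H1)–(H4).** Using $\Psi$ as an identification, we write
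$$\mathscr M=A\rtimes\Gamma=B\rtimes\Lambda,\qquad M=L\Gamma=L\Lambda,\qquad B=L^\infty(Z).$$
By (H2), $M$ is a factor, so its two canonical traces agree. Lemmas 2.2 and 2.3 apply to both decompositions. The symbols $E$, $e_B$ and $\mathrm d$ refer to the $\Lambda$-decomposition, and $E_A$ is the expectation onto $A$.

## 4. The boundary algebra is a crossed product by $\Lambda$

**Lemma 4.1.** *Every $\Gamma$-equivariant ucp map $\Phi:C(X)\to\mathscr M$ is a convex combination of $\theta_1,\dots,\theta_r$.*

*Proof.* By (H3), $E_A\circ\Phi=\sum_i\alpha_i\theta_i$. So $[E_A\Phi(f_k^*f_l)]$ is pointwise a sum of $r$ matrices of rank at most one. Lemma 2.3, applied to the $\Gamma$-decomposition, gives $\Phi=E_A\circ\Phi$. ∎

Fix $x_0\in X$. Define a $\Gamma$-equivariant unital $\ast$-homomorphism $\iota:C(X)\to\mathbb B(L^2M)$ by $\iota(f)\hat u_g=f(gx_0)\hat u_g$. The set
$$\mathcal V=\{\mathrm d(a\,\iota(f)\,b):a,b\in M,\ f\in C(X)\}\subset\ell^\infty\Lambda$$
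is $\Lambda$-invariant. The next lemma transfers the finiteness in (H3) from $\Gamma$ to $\Lambda$.

**Lemma 4.2.** *Let $m:\ell^\infty\Lambda\to B$ be a $\Lambda$-equivariant ucp map. For every finite family $(F_k)$ in $\mathcal V$, the matrix $[m(F_k^*F_l)]$ has rank at most $r$ almost everywhere.*

*Proof.* Let $\tilde m$ be given by Lemma 2.1. It is $M$-bimodular, so $\tilde m\circ\iota$ is $\Gamma$-equivariant. By Lemma 4.1,
$$\tilde m\circ\iota=\sum_i\alpha_i\theta_i.\tag{4.1}$$
Put $\mathcal K=L^2\mathscr M$, and let $V:\mathcal K\to\mathcal E$ be the minimal Stinespring dilation of $\tilde m$. Thus $\mathbb B(L^2M)$ acts on the left of $\mathcal E$, possibly not normally, and $V^*QV=\tilde m(Q)$. We have $aV=Va$ for $a\in M$. Since $\tilde m$ takes values in $\mathscr M$, the formula $(QV\xi)x=QV(\xi x)$ defines a commuting right action of $\mathscr M$ on $\mathcal E$.

*Step 1: a normal submodule.* Let $\mathcal E_e$ be the closed span of the vectors $FV\xi$ with $F\in\ell^\infty\Lambda$ and $\xi\in L^2(Z)$. Let $p_e$ be the projection onto it. For two such vectors and $Q\in\mathbb B(L^2M)$,
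$$\langle QFV\xi,F'V\xi'\rangle=\langle E\tilde m(F'^*QF)\xi,\xi'\rangle=\langle m(F'^*\mathrm d(Q)F)\xi,\xi'\rangle .$$
Therefore
$$p_eQp_e=\mathrm d(Q)p_e.\tag{4.2}$$
In particular $p_eap_e=\tau(a)p_e$ for $a\in M$. So the closed span of $M\mathcal E_e$ is isomorphic to $L^2M\otimes\mathcal E_e$ as a left module, and $M$ acts normally on it. The projection onto this span is the orthogonal sum $p=\sum_sp_s$, where $p_s=v_sp_ev_s^*$.

The space $\mathcal E_e$ is invariant under the right action of $B$ and under the unitaries $U_t\zeta=v_t\zeta v_t^*$. Hence each $p_s$ commutes with the right action of $B$, and $U_tp_sU_t^*=p_{tst^{-1}}$. It follows that $p$ commutes with the left action of $M$ and with the right actions of $B$ and $\Lambda$.

*Step 2: finitely many intertwiners.* By (4.1), the formula
$$I(\iota(f)V\xi)=\big(\sqrt{\alpha_i}\,\theta_i(f)\xi\big)_{i=1}^r$$
defines an isometry from the closed span of $\iota(C(X))V\mathcal K$ into $\mathcal K^{\oplus r}$. It intertwines the left actions of $\Gamma$ and the right actions of $\mathscr M$, and so does its adjoint.

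Define $R_i:\mathcal K\to p\mathcal E$ by $R_i\xi=\sqrt{\alpha_i}\,pI^*(0,\dots,\xi,\dots,0)$, with $\xi$ in position $i$. Then
$$p\,\iota(f)V=\sum_iR_i\,\theta_i(f).\tag{4.3}$$
Each $R_i$ intertwines the right actions of $B$ and $\Lambda$, and the left actions of $\Gamma$. Both $\mathcal K$ and $p\mathcal E$ are normal left $M$-modules. So $R_i$ is left $M$-linear, and in particular it intertwines the left actions of $\Lambda$.

*Step 3: the intertwiners preserve the grading.* Fix $i$. The operator $c_s=e_BR_i^*p_sR_ie_B$ on $L^2(Z)$ commutes with $B$, so it lies in $B$. We have $\sum_sc_s\le\|R_i\|^2$ and $\sigma_t(c_s)=c_{tst^{-1}}$. Lemma 2.2 gives $R_iL^2(Z)\subset\mathcal E_e$. Hence $R_i(v_sL^2(Z))\subset v_s\mathcal E_e$ for all $s$, and so
$$p_eR_i=R_ie_B.\tag{4.4}$$

*Step 4: the rank bound.* Let $a,b\in M$, $f\in C(X)$ and $\xi\in L^2(Z)$. By (4.2)–(4.4),
$$\mathrm d(a\iota(f)b)V\xi=p_e\,a\,p\,\iota(f)Vb\xi=\sum_ip_eR_i\,a\theta_i(f)b\,\xi=\sum_iR_i\,E(a\theta_i(f)b)\,\xi .$$
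So there are $h_{ik}\in B$ with $F_kV\xi=\sum_iR_ih_{ik}\xi$ for all $\xi\in L^2(Z)$. The operators $g_{ij}=e_BR_i^*R_je_B$ also lie in $B$. Taking inner products gives
$$m(F_k^*F_l)=\sum_{i,j=1}^rh_{ik}^*\,g_{ij}\,h_{jl}.$$
This matrix has rank at most $r$ almost everywhere. ∎

**Proposition 4.3.** *Put $B_+=B\cap\mathscr B_+$. Then $\mathscr B_+=B_+\rtimes\Lambda$ and $\Theta(B_+)\subset B$.*

*Proof.* By (H1) and Lemma 2.1 for the group $\Gamma$, there is an $M$-bimodular ucp map $\phi:\mathbb B(L^2M)\to\mathscr B_+$. Its restriction to $\ell^\infty\Lambda$ is $\Lambda$-equivariant. Put $m=E\circ\phi|_{\ell^\infty\Lambda}$. Lemmas 4.2 and 2.3 give $\phi=m$ on $\mathcal V$.

Let $\theta=\tilde m\circ\iota$. By Lemma 4.1 it takes values in $A$. For $a,b\in M$ and $f\in C(X)$,
$$\phi\big(\mathrm d(a\iota(f)b)\big)=m\big(\mathrm d(a\iota(f)b)\big)=E(a\theta(f)b).\tag{4.5}$$
The left side lies in $\mathscr B_+$ and the right side lies in $B$. So all $\Lambda$-Fourier coefficients of $\theta(f)$ lie in the $\Lambda$-invariant algebra $B_+$. Therefore
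$$\theta(f)\in B_+\rtimes\Lambda\subset\mathscr B_+.$$
Since $A\cap\mathscr B_+=A_+$, (H3) forces $\theta=\theta_+$. Thus $B_+\rtimes\Lambda$ contains $A_+$ and $M$, and so it equals $\mathscr B_+$.

The same argument applies to $\Theta\circ\phi$, which takes values in $\mathscr B_-$. It gives (4.5) with $\Theta\circ\phi$ and $\theta_-$ in place of $\phi$ and $\theta_+$. Comparing the two formulas,
$$\Theta\big(E(a\theta_+(f)b)\big)=E(a\theta_-(f)b)\in B.$$
The elements $a\theta_+(f)b$ span a weak\* dense subspace of $\mathscr B_+$, and $E(\mathscr B_+)=B_+$. So $\Theta(B_+)\subset B$. ∎

## 5. Recovering all powers of the boundary

Write $B_+=L^\infty(Y,\mu)$ and
$$\mathscr B=\mathscr B_+=L^\infty(X)\rtimes\Gamma=L^\infty(Y)\rtimes\Lambda,\qquad\mathcal H=L^2\mathscr B.$$
Using product measures, put $\mathscr M_n^\Gamma=L^\infty(X^n)\rtimes\Gamma$ and $\mathscr M^\Lambda_n=L^\infty(Y^n)\rtimes\Lambda$. Let $j_k^\Gamma$ and $j_k^\Lambda$, $1\le k\le n$, be the coordinate embeddings of $\mathscr B$ into these algebras. They are the identity on $M$. For $n=2$ we have $\mathscr M_2^\Gamma=\mathscr M$, $j_1^\Gamma=\mathrm{id}$ and $j_2^\Gamma=\Theta|_{\mathscr B}$.

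For $\xi,\xi'\in L^2(Y)\subset\mathcal H$ and $a\in M$, we have $\langle\xi a,\xi'\rangle=\tau(a)\langle\xi,\xi'\rangle$. So there is a unitary on the $n$-fold Connes tensor product,
$$W_n^\Lambda:\mathcal H^{\otimes_Mn}\to L^2\mathscr M_n^\Lambda,\qquad\xi_1\otimes_M\cdots\otimes_M\xi_nv_s\mapsto(\xi_1\otimes\cdots\otimes\xi_n)v_s\quad(\xi_k\in L^2(Y)).$$
It carries the left action of $x\in\mathscr B$ to left multiplication by $j_1^\Lambda(x)$, and the right action to right multiplication by $j_n^\Lambda(x)$.

Let $\Sigma^\Lambda$ be the $M$-bimodular unitary of $\mathcal H\otimes_M\mathcal H$ with $\Sigma^\Lambda(\xi\otimes_M\eta)=\eta\otimes_M\xi$ for $\xi,\eta\in L^2(Y)$. Let $\Sigma_k^\Lambda$ be its copy on factors $k$ and $k+1$ of $\mathcal H^{\otimes_Mn}$. Under $W_n^\Lambda$, it becomes the transposition of these two coordinates of $Y^n$. Hence
$$(W_n^\Lambda)^*j_k^\Lambda(x)W_n^\Lambda=\operatorname{Ad}(\Sigma_{k-1}^\Lambda\cdots\Sigma_1^\Lambda)(x\otimes1\otimes\cdots\otimes1).\tag{5.1}$$
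Define $W_n^\Gamma$ and $\Sigma^\Gamma$ in the same way, using $L^2(X)\subset\mathcal H$. They satisfy the same formula, on the same space $\mathcal H^{\otimes_Mn}$.

**Lemma 5.1.** *The $\mathscr B$-bimodule $\mathcal H\otimes_M\mathcal H$ is irreducible.*

*Proof.* Using $W_2^\Gamma$, let $R$ be an operator on $L^2\mathscr M$ commuting with the left action of $\mathscr B_+$ and the right action of $\mathscr B_-$. Let $e_g$ be the projection onto $u_gL^2(X^2)$, and write $e_A$ for the projection onto $L^2(X^2)$.

The operator $c_g=e_AR^*e_gRe_A$ on $L^2(X^2)$ commutes with $A_+$ and $A_-$, so it lies in $A$. Since $R$ is $M$-bimodular, the family $(c_g)$ satisfies the hypotheses of Lemma 2.2. So $R$ preserves $L^2(X^2)$. Its restriction there is a $\Gamma$-invariant element of $A$, hence a scalar by (H2). As $R$ commutes with each $u_g$, it is a scalar. ∎

**Proposition 5.2.** *For every $n$ there is an isomorphism $\mathscr M_n^\Gamma\to\mathscr M_n^\Lambda$ sending $j_k^\Gamma(x)$ to $j_k^\Lambda(x)$ for all $k$ and all $x\in\mathscr B$.*

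*Proof.* We first treat $n=2$. By Proposition 4.3, $B_0=B_+\vee\Theta(B_+)$ is a $\Lambda$-invariant subalgebra of $B$, and $B_0\rtimes\Lambda$ contains $\mathscr B_+\vee\mathscr B_-=\mathscr M$. So $B_0=B$. We may therefore identify $Z$ equivariantly with $(Y^2,\rho)$ for a quasi-invariant probability measure $\rho$, in such a way that $b\,\Theta(b')=b\otimes b'$ for $b,b'\in B_+$. We must show that $\rho\sim\mu^{\otimes2}$.

Let $\xi\in L^2(Z)\subset L^2\mathscr M$ be the vector implementing $\rho$. Write $W_2^\Lambda(W_2^\Gamma)^*\xi=\sum_s\eta_sv_s$ with $\eta_s\in L^2(Y^2,\mu^{\otimes2})$. For $b,b'\in B_+$,
$$\int b\otimes b'\,d\rho=\langle b\,\xi\,\Theta(b'),\xi\rangle=\sum_s\int b(y)\,b'(s^{-1}y')\,|\eta_s(y,y')|^2\,d\mu(y)\,d\mu(y').$$
Thus $\rho\ll\mu^{\otimes2}$.

A bounded $\Lambda$-invariant function on $(Y^2,\mu^{\otimes2})$ is central in $\mathscr M_2^\Lambda$. It therefore defines a $\mathscr B$-bimodule endomorphism of $\mathcal H\otimes_M\mathcal H$, and it is constant by Lemma 5.1. So $\mu^{\otimes2}$ is ergodic, and the quasi-invariant measure $\rho$ is equivalent to it. This proves the case $n=2$.

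Let $T:L^2\mathscr M_2^\Gamma\to L^2\mathscr M_2^\Lambda$ be the induced unitary between the standard forms. By Lemma 5.1, $(W_2^\Lambda)^*TW_2^\Gamma$ is a scalar. Our isomorphism intertwines the flip automorphisms of the two algebras. So, after identification by $T$, the two flip unitaries implement the same automorphism, both for the left action and for the right action of $\mathscr M$. Since $\mathscr M$ is a factor, they agree up to a scalar. Hence $\Sigma^\Lambda\in\mathbb T\,\Sigma^\Gamma$.

By (5.1), $W_n^\Lambda(W_n^\Gamma)^*$ now conjugates $j_k^\Gamma(x)$ to $j_k^\Lambda(x)$ for every $k$. These elements generate the two algebras. ∎

## 6. Proof of Theorem A

Let $p\in L^\infty(X^3)$ be the indicator of a fundamental domain. View it in $\mathscr M_4^\Gamma$ as a function of the first three coordinates. Then $\sum_gu_gpu_g^*=1$, and $p$ commutes with $j_4^\Gamma(f)$ for all $f\in L^\infty(X)$.

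Proposition 5.2 sends $p$ to a projection $q$ in the subalgebra $\mathscr M_3^\Lambda\subset\mathscr M_4^\Lambda$ generated by the first three copies of $\mathscr B$. It satisfies
$$\sum_{g\in\Gamma}u_gqu_g^*=1,\qquad[q,j_4^\Lambda(f)]=0\quad(f\in L^\infty(X)).$$

Apply the regular representation (2.1) of $\mathscr M_4^\Lambda$. At a point $(\omega,y)\in Y^3\times Y$, the element $q$ becomes a projection $q_\omega$ on $L^2M$ depending only on $\omega$. The element $j_4^\Lambda(f)$ becomes $\pi_y(f)$, where $\pi$ is the regular representation of $\mathscr B=L^\infty(Y)\rtimes\Lambda$. By normality and Fubini's theorem, we can fix one $\omega$ such that
$$\sum_gu_gq_\omega u_g^*=1,\qquad[q_\omega,\pi_y(f)]=0$$
for almost every $y$ and all $f$ in a countable dense subset of $C(X)$.

The vectors $u_g^*\hat1$ form an orthonormal basis of $L^2M$, so
$$\operatorname{Tr}(q_\omega)=\sum_g\langle u_gq_\omega u_g^*\hat1,\hat1\rangle=1.$$
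Thus $q_\omega$ is the projection onto the line through a unit vector $\zeta$, and $(u_g\zeta)_{g\in\Gamma}$ is an orthonormal basis. The unitary $\hat u_g\mapsto u_g\zeta$ commutes with $M$. It is therefore right multiplication by a unitary $u\in M$, and $\zeta=\hat u$.

For $f$ in our dense set, $\pi_y(f)\hat u\in\mathbb C\hat u$ for almost every $y$. Hence, for $s\neq e$,
$$E(v_s^*u^*fu)(y)=\langle\pi_y(f)\hat u,\widehat{uv_s}\rangle=0 .$$
This proves $u^*A_+u\subset B_+$. Applying $\Theta$, which fixes $u$, gives $u^*A_-u\subset\Theta(B_+)\subset B$. So $u^*Au\subset B$. By (H1), $A$ is maximal abelian in $\mathscr M$, and therefore $u^*Au=B$.

We now use a simple observation.

$(\ast)$ *A unitary $a=\sum_ga_gu_g\in M$ that normalizes $A$ is a scalar multiple of a single $u_g$.*

Indeed, put $\alpha=\operatorname{Ad}a|_A$ and compare Fourier coefficients in $aF=\alpha(F)a$. Every $g$ with $a_g\ne0$ acts on $A$ as $\alpha$. The action is faithful, so there is only one such $g$.

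By $(\ast)$, each $uv_su^*$ is a scalar multiple of some $u_{\varepsilon(s)}$, and $\varepsilon:\Lambda\to\Gamma$ is a homomorphism. It is bijective because the elements $uv_su^*$ form an orthonormal basis of $L^2M$. With $\delta=\varepsilon^{-1}$ we get $u^*u_gu=\chi(g)v_{\delta(g)}$ for a character $\chi$. The isomorphism $\operatorname{Ad}u^*:A\to B$ is $\delta$-equivariant, and its point realization is the required map $\Delta$. Together with Proposition 3.1, this proves Theorem A. ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* By Theorem A, after composing with $\operatorname{Ad}u$ for some $u\in\mathcal U(M_2)$ and removing a character, the isomorphism comes from a conjugacy of the actions. Use it to identify the two groups and the two algebras $L^\infty(G_j/H_j)$. We obtain one $\Gamma$-algebra $A$ with subalgebras $A^j_\pm\cong L^\infty(X_j)$.

By amenability there are equivariant ucp maps $C(X_2)\to A_+^1$ and $C(X_1)\to A_+^2$. By (H3), they extend to normal equivariant ucp maps
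$$\Phi=\sum_{w\in\mathscr W_2}\alpha_w\Theta_w:A_+^2\to A_+^1,\qquad\Phi':A_+^1\to A_+^2.$$
The uniqueness statement in (H3) shows that these maps are mutually inverse. Mutually inverse ucp maps are multiplicative. The points $wP_2$ are distinct, so exactly one $\alpha_w$ is nonzero. Thus $A_+^1$ is a Weyl translate of $A_+^2$. The same argument applies to $A_-^1$.

After composing with a Weyl automorphism, we have $A_+^1=A_+^2$ and $A_-^1=\Theta_w(A_+^2)$ for some $w$. These two algebras generate $A$, and they consist of functions that are right invariant under $P_2\cap wP_2w^{-1}$. By fact (b) of Section 3, $w=w_0$, so $A_-^1=A_-^2$. The two resulting equivariant isomorphisms $L^\infty(X_1)\to L^\infty(X_2)$ agree by (H3). So the conjugacy has the form $\psi\times\psi$, which proves the first assertion.

Now suppose $\Psi=\operatorname{Ad}(u)\circ\Theta_w\circ\Psi_{\chi,\delta,\psi}$ is an automorphism fixing $M$ pointwise. Lemma 4.1 gives $\Psi(A_\pm)\subset A$, so $\Psi(A)=A$ by maximality. By $(\ast)$, $u$ is a multiple of some $u_g$, and we absorb $\operatorname{Ad}u_g$ into $(\delta,\psi)$. Then $\chi=1$ and $\delta=\mathrm{id}$, and (H3) gives $\psi=\mathrm{id}$. So $\Psi=\Theta_w$.

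In particular, $\{\Theta_w\}$ is normal in the automorphism group of the inclusion, and $\Theta_w\circ\Psi_{\chi,\delta,\psi}$ is the identity only when all the data are trivial. These automorphisms therefore form the group $(\operatorname{Hom}(\Gamma,\mathbb T)\times\mathscr W)\rtimes\mathcal N$. By $(\ast)$, its intersection with $\operatorname{Ad}\mathcal U(M)$ is the subgroup $\Gamma<\mathcal N$. ∎

*Proof of Corollary C.* These Lie groups are of the form $\bar G$, with all $k_i=\mathbb R$. A Lie group isomorphism carrying $\Gamma_1$ onto $\Gamma_2$ induces a boundary conjugacy. By Theorem B, it suffices to show that every boundary conjugacy $(\delta,\psi)$ arises in this way.

If one of the groups is not $\mathrm{PSL}_2(\mathbb R)$, Mostow–Prasad–Margulis rigidity [Mo, §15.1] extends $\delta$ to an isomorphism $\bar G_1\to\bar G_2$. The induced boundary map equals $\psi$ by (H3).

If both groups are $\mathrm{PSL}_2(\mathbb R)$, we use Sullivan's cross-ratio argument [Su]. The measure $|x-y|^{-2}dx\,dy$ on $\mathbb P^1(\mathbb R)^2$ is invariant and ergodic for both lattices, so $\psi\times\psi$ scales it by a constant. If $J$ is the Radon–Nikodym derivative of $\psi$, this says that
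$$|\psi(x)-\psi(y)|^2=c\,J(x)J(y)\,|x-y|^2\quad\text{a.e.}$$
So $\psi$ preserves the absolute cross-ratios of almost every quadruple. Fix a generic triple, and use Möbius maps to normalize both it and its image to $(0,1,\infty)$. Then $|\psi(x)|=|x|$ and $|\psi(x)-1|=|x-1|$, so $\psi(x)=x$ almost everywhere. Thus the original $\psi$ agrees almost everywhere with an element of $\mathrm{PGL}_2(\mathbb R)$, which conjugates $\Gamma_1$ onto $\Gamma_2$. ∎

## 8. Proof of Proposition D

Let $\Gamma=(\mathbb Z/2)^2*(\mathbb Z/2)^2$ and $\Lambda=\mathbb Z/4*\mathbb Z/4$. Only $\Lambda$ has elements of order four, so the groups are not isomorphic.

The quaternion subgroup of $\mathrm{SL}_2(\mathbb F_3)$ lifts to $\mathrm{SL}_2(\mathbb Z_3)$, because its order is prime to $3$. Modulo $\pm1$, it acts simply transitively on the four edges at a vertex of the Bruhat–Tits tree. Two such groups at adjacent vertices generate their free product, which acts simply transitively on the edges of the tree. So $\Gamma$ is a lattice in $\mathrm{PSL}_2(\mathbb Q_3)$. Its boundary $X=G/P$ is the space of infinite reduced words, with the class of the uniform measure $\nu$. Let $Y$ be the corresponding space for $\Lambda$.

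Both groups of order four have group algebra $\mathbb C^4$ with the uniform trace. Taking free products gives a trace-preserving $\ast$-isomorphism $\alpha:\mathbb C\Gamma\to\mathbb C\Lambda$, implemented by a unitary $T:\ell^2\Gamma\to\ell^2\Lambda$. This unitary preserves the span of the reduced words of a given length that begin in a given free factor. In particular, it intertwines the projections $p$ onto the words beginning in the first factor.

The images of $\mathbb C\Gamma$ and $p$ in the Calkin algebra generate a nonzero quotient of the full crossed product of $C(X)$ by $\Gamma$. The action is topologically amenable, minimal and topologically free, so this crossed product is simple and equals $C(X)\rtimes_r\Gamma$. The same holds for $\Lambda$. Hence $\alpha$ extends to an isomorphism
$$C(X)\rtimes_r\Gamma\to C(Y)\rtimes_r\Lambda$$
sending $p$ to $p$. Here $p$ has become the indicator of the set $X'$ of infinite words beginning in the first factor.

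The elements $u_gpu_h^*$ span a dense subspace. The canonical state $\varphi$ defined by $\nu$ satisfies $\varphi(u_gpu_h^*)=\delta_{g,h}\,\nu(gX')$. If $g$ has length $n\ge1$, then $\nu(gX')$ equals $\frac12 3^{-n}$ when $g$ ends in the second factor, and $1-\frac12 3^{-n}$ otherwise. So $\varphi(apb^*)=\langle D\hat a,\hat b\rangle$ for $a,b\in\mathbb C\Gamma$, where $D$ is a diagonal operator that $T$ carries to its analogue for $\Lambda$.

Our isomorphism therefore preserves the canonical states. It extends to an isomorphism $L^\infty(X)\rtimes\Gamma\to L^\infty(Y)\rtimes\Lambda$ of the GNS closures, which carries $L\Gamma$ onto $L\Lambda$. ∎
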